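# Absence of a measurement-induced phase transition in strongly disordered fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Field theory predicts that monitored free fermions in dimension $d>1$ pass from an area$\times$log law to an area law at a critical measurement rate, which weak quenched disorder lowers. That theory is not controlled when disorder dominates over measurement, so it leaves open whether the critical rate ever vanishes. In this work we prove that it does. For the Anderson model with continuously monitored density, in any dimension, there is a finite disorder strength beyond which the averaged entanglement entropy obeys an area law at every nonzero measurement rate. The bound is uniform in the rate. Correlations decay at least as a stretched exponential, and mixed Gaussian states purify in a time polylogarithmic in the volume. The proof is a multiscale analysis of the Keldysh Green's function of individual trajectories with their exact Born weights.

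## I. Introduction

Local measurements compete with unitary dynamics and can drive measurement-induced phase transitions (MIPTs) in the entanglement of quantum trajectories [1,2]. For free fermions, this problem is closely related to Anderson localization in $d+1$ dimensions [3]. With a conserved charge, a nonlinear sigma model (NL$\sigma$M) predicts only an area law in $d=1$. In $d>1$ it predicts a transition to an area$\times$log phase at weak monitoring [4–7].

Liao, Matheussen and Zhang [8] added a static random potential and obtained the same NL$\sigma$M with modified parameters. Reference [9] reached the same conclusion in $d=1$. The derivation in Ref. [8] requires small disorder and measurement scattering rates, $\gamma_{\mathsf D}$ and $\gamma_{\mathsf m}$, and it excludes the regime $\gamma_{\mathsf m}\ll\gamma_{\mathsf D}$. Its formulas can be extrapolated into that regime in two conflicting ways. The linear law $\gamma_{\mathsf m}^c=\tilde\gamma_c-\gamma_{\mathsf D}$ reaches zero at finite disorder. The stiffness including massive modes, proportional to $[\gamma_{\mathsf m}(\gamma_{\mathsf m}+\gamma_{\mathsf D})]^{-1/2}$, diverges as $\gamma_{\mathsf m}\to0$ and suggests a critical phase at every disorder strength.

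Localization of the unmonitored system does not settle the question, because weak measurements or noise restore transport [10,11]. Szyniszewski, Lunt and Pal [12] argued heuristically, in one dimension, that weak monitoring preserves the area law when the orbitals are tightly localized. For interacting localized chains, numerical studies have reported both a vanishing critical rate [13] and one that is exponentially small in the disorder [14]. Simulations cannot easily tell these alternatives apart.

In this work we prove that the critical rate of free fermions is exactly zero beyond a finite disorder strength, in every dimension. There are three difficulties. The Born rule correlates the entire measurement record. The estimates must survive the limit of vanishing measurement rate. Rare resonant regions are static, so they form infinitely long columns in space-time.

We use the multiscale strategy of Fröhlich and Spencer [15] and von Dreifus and Klein [16], which Campanino and Klein [17] applied to columnar disorder in lattice models. The ingredients specific to monitoring are as follows. The Born weight cancels the denominator of the Green's function, which replaces the Wegner estimate. All cutoffs are made in the eigenbasis of the Hamiltonian, so the measurement rate only sets the unit of time. Finally, an excitation confined to a few columns is detected quickly, which gives decay along them.

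Section II defines the model, states the theorem and introduces the Green's function. Section III contains the multiscale analysis, and Sec. IV deduces the area law. Section V discusses open questions. Three technical lemmas are proved in the Appendices.

## II. Model and Keldysh Framework

### A. Monitored dynamics and main result

Let $\Lambda\subset\mathbb Z^d$ be a finite box. We write $|x|$ for the maximum norm and $B_r(x)=\{y\in\Lambda:|y-x|\le r\}$. The Hamiltonian $H$ is the second quantization of

$$h=-J\sum_{\langle x,y\rangle}\big(|x\rangle\langle y|+|y\rangle\langle x|\big)+\sum_xV_x|x\rangle\langle x| ,$$

where $J>0$ and the $V_x$ are independent and uniform on $[-W,W]$. Every density $n_k$ is monitored at rate $\gamma$. The unnormalized state is $K(t,0)\psi$, where $K$ solves the Itô equation

$$dK=\Big[-iH\,dt+\sum_k\Big(\sqrt\gamma\,n_k\,dY_k-\frac\gamma2n_k^2\,dt\Big)\Big]K .\tag{1}$$

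Under a reference measure $\mathbb P_0$, the records $Y_k$ are independent Brownian motions, and $\mathbb E_0K^\dagger K=1$. The Born measure is $d\mathbb P=\|K(t,0)\psi\|^2d\mathbb P_0$ [18]. This is the continuum limit of the Kraus operators of Ref. [8], with $\gamma=\kappa/2$.

A Slater determinant remains one under this evolution. We denote by $P_t$ the projector on its occupied orbitals, so that $\langle c_y^\dagger c_x\rangle=\langle x|P_t|y\rangle$. The symbol $\mathbb E$ is the Born average at fixed potential, and an overline also includes the disorder average. For $A\subset\Lambda$, $S_A$ is the entanglement entropy and $\partial A$ is the set of sites of $A$ at distance one from $\Lambda\setminus A$.

**Theorem.** *For every $d\ge1$ there are constants $w_0,C,\zeta>0$, depending only on $d$, with the following property. Let $W\ge w_0J$. Then for all $\gamma>0$, all boxes $\Lambda$, all times $T$ and every initial Slater determinant,*

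$$\overline{\Big(\sum_{y:|y-k|>r}|\langle c_k^\dagger c_y\rangle_T|^2\Big)^{1/2}}\le Ce^{-\min(r,\gamma T)^\zeta}\qquad(k\in\Lambda,\ r\ge0),\tag{2}$$

$$\overline{S_A(T)}\le C|\partial A|+C|A|\,e^{-(\gamma T)^\zeta}\qquad(A\subset\Lambda).\tag{3}$$

*For a mixed, number-conserving Gaussian initial state, the entropy of the whole system satisfies*

$$\overline{S(\rho_T)}\le C|\Lambda|\,e^{-(\gamma T)^\zeta}.\tag{4}$$

From now on we measure time in units of $1/\gamma$. This sets $\gamma=1$ in Eq. (1) and rescales $h$ without changing its eigenvectors. Constants denoted by $C$ depend only on $d$.

### B. Localized modes

Choose an orthonormal eigenbasis of $h$, and assign each eigenvector to a site where its modulus is maximal. Let $\Pi_x$ project on the eigenvectors assigned to $x$, and put $\Pi_X=\sum_{x\in X}\Pi_x$. The $\Pi_x$ are mutually orthogonal, sum to one, and commute with $h$. Define

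$$a(x,k)=\big\|\Pi_x|k\rangle\big\| .$$

**Lemma 1** (Appendix A). *Fix $\varepsilon\le e^{-3}$ and let $W/J$ be sufficiently large. For each pair $x\ne k$ there is an event, "the pair is resonant", of probability at most $\varepsilon^{|x-k|}$. It depends only on the potential within distance $|x-k|/2$ of the two sites. If it does not occur, then $a(x,k),a(k,x)\le\varepsilon^{|x-k|}$.*

We call a region *$\lambda$-short* if no resonant pair longer than $\lambda$ has an endpoint in it. For $y$ in such a region and any $k$,

$$a(y,k),\,a(k,y)\le\min(1,e^{\lambda-|y-k|}),\qquad \operatorname{rank}\Pi_y\le\sum_ka(y,k)\le C\lambda^d .\tag{5}$$

We also need auxiliary models in which $n_k$ is replaced in Eq. (1) by $c^\dagger(e_k)c(e_k)$, for vectors with $\|e_k\|\le1$. We write $p_k=|e_k\rangle\langle e_k|$. *Model $X$* has one-particle space $\mathcal H_X=\operatorname{Ran}\Pi_X$, vectors $e_k=\Pi_X|k\rangle$ for $k\in\Lambda$, and Born measure $\mathbb P^X$. The physical model is $X=\Lambda$. Unless stated otherwise, initial states are Slater determinants.

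In all these models $n_k^2=\|e_k\|^2n_k$, so $K(t,s)$ is the second quantization of an invertible matrix $N^+(t,s)$. With $N^-=(N^{+\dagger})^{-1}$,

$$Kc^\dagger(v)=c^\dagger(N^+v)K,\qquad Kc(v)=c(N^-v)K .\tag{6}$$

By Girsanov's theorem, $dY_k=b_k\,dt+d\xi_k$ under the Born measure, where the $\xi_k$ are independent Brownian motions and $b_k=2\langle n_k\rangle\in[0,2]$. Therefore

$$dN^\pm=\Big[-ih\,dt+\sum_kp_k\big(\pm d\xi_k+\beta_k^\pm dt\big)\Big]N^\pm .\tag{7}$$

Here $\beta_k^+=b_k-\frac12\|e_k\|^2$ and $\beta^-_k=-b_k+\frac32\|e_k\|^2$, so $|\beta_k^\pm|\le2$.

### C. Green's function of a single trajectory

For a final time $T$, we parameterize the Keldysh contour by $\sigma\in[0,2T]$. We write $\sigma^*=2T-\sigma$, and the physical time is $\min(\sigma,\sigma^*)$. For $s\le t\le T$ set

$$U(t,s)=N^+(t,s),\qquad U(s^*,t^*)=N^+(t,s)^\dagger ,$$

and extend $U$ to all pairs by $U(\sigma,\sigma')U(\sigma',\sigma'')=U(\sigma,\sigma'')$. The Green's function and its symmetry are

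$$G(\sigma,\sigma')=U(\sigma,T)\big(1_{\sigma\ge\sigma'}-P_T\big)U(T,\sigma'),\qquad G(\sigma,\sigma')^\dagger=G(\sigma'^*,\sigma^*).\tag{8}$$

*A priori bound.* Let $v,v'$ be unit vectors. By Eq. (6), $\langle v,G(\sigma,\sigma')v'\rangle$ equals, up to a sign, the contour amplitude with $c(v)$ inserted at $\sigma$ and $c^\dagger(v')$ at $\sigma'$, divided by $\|K(T,0)\psi\|^2$. Cutting the contour at $T$ writes that amplitude as $\langle\Psi_1,\Psi_2\rangle$. Each $\Psi_i$ is a forward evolution of $\psi$ with operators of norm at most one inserted at fixed times, so $\mathbb E_0\|\Psi_i\|^2\le1$. The Born weight cancels the denominator, which gives

$$\mathbb E|\langle v,Gv'\rangle|=\mathbb E_0|\langle\Psi_1,\Psi_2\rangle|\le1,\qquad \mathbb E\|G(\sigma,\sigma')\|\le(\dim\mathcal H_X)^2 .\tag{9}$$

*Decay of an added particle or hole.* Define

$$\Phi^+(t,s)=(1-P_t)N^+(t,s),\qquad\Phi^-(t,s)=P_tN^-(t,s).$$

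For the contour with final time $t$, these equal $G(t,s)$ and $-G(t,2t-s)$. Let $\phi_t=\Phi^\pm(t,s)v$ with $\|v\|=1$, and let $\hat\phi_t=\phi_t/\|\phi_t\|$.

By Eq. (6), $\|\phi_t\|=\|K(t,s)\psi'\|/\|K(t,s)\psi_s\|$, where $\psi_s$ is the state at time $s$ and $\psi'=c^\dagger(v)\psi_s$ or $c(v)\psi_s$. The two evolved states differ by the orbital $\hat\phi_t$, so their densities differ by $\Delta_k=\pm|\langle k|\hat\phi_t\rangle|^2$. Itô's formula gives $d\ln\|K\psi\|^2=2\sum_k(\langle n_k\rangle dY_k-\langle n_k\rangle^2dt)$ for either state. Subtracting,

$$\|\phi_t\|=\|\phi_s\|\,\mathcal E_t\,\exp\Big(-\frac12\int_s^t\sum_k|\langle k|\hat\phi_u\rangle|^4du\Big),\tag{10}$$

where $\mathcal E_t$ is the exponential martingale of $\sum_k\int_s^t\Delta_kd\xi_k$. In particular $\|\phi_t\|$ is a supermartingale. The ratio formula also gives $\mathbb E\|\phi_t\|^2\le1$. If $\phi_s=0$, then $\phi_t$ vanishes identically.

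### D. Locality

The *patch of scale $L$ at $x$* is defined on $B=B_{L^3}(x)$ by the vectors $e'_k=\Pi_{X\cap B}|k\rangle$ for $k\in B$, and $e_k'=0$ otherwise. Driving it with the record of model $X$ gives propagators $N'^\pm$ and $U'$. They commute with $\Pi_B$ and depend only on the records in $B$.

In the next two lemmas, $\lambda$ is sufficiently large, $\mu=\lambda^{-d-2}$ and $L\ge\mu^{-8}$.

**Lemma 2** (Appendix B). *Let $y\in B_{L^2}(x)$.*

*(a) If $B_{L^3}(x)$ is $\lambda$-short and $t-s\le L$, then $\mathbb E\|(N^\pm-N'^\pm)(t,s)\Pi_y\|\le e^{-L^2}$ in every model $X$.*

*(b) Suppose $X\cup\{x\}\subset B_R(x_0)$, where $L^3\le R\le e^L$ and $B_{3R}(x_0)$ is $\lambda$-short. Then for $z,z'\in X$ and $|\sigma-\sigma'|\le L$,*

$$\mathbb E\|\Pi_zU(\sigma,\sigma')\Pi_{z'}\|\le C\lambda^de^{C|\sigma-\sigma'|-\mu|z-z'|/3},\tag{11}$$

$$\mathbb E\|\Pi_y(U-U')(\sigma,\sigma')\|\le e^{-L^2}.\tag{12}$$

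**Lemma 3** (Appendix C). *Let $D_i=B_{L^{d+3}}(x_i)$, $i=1,\dots,m$, be disjoint and $\lambda$-short. Let the event $E_i$ depend only on the records in $B_{L^3}(x_i)$ during $[0,2L]$. Then*

$$\mathbb P^X\Big(\bigcap_iE_i\Big)\le\prod_i\Big[\sup_\psi\mathbb P_\psi^{X\cap D_i}(E_i)+e^{-L}\Big]+me^{-L},$$

*where the supremum runs over initial Slater determinants.*

## III. Multiscale Analysis

Fix a large integer $L_0$, depending only on $d$, and set

$$\alpha=30d^2,\qquad L_{n+1}=L_n^\alpha,\qquad\lambda_n=L_n^{1/\alpha^2}.$$

We choose $\varepsilon$ after $L_0$, and Lemma 1 then fixes $w_0$. When passing from $n$ to $n+1$ we abbreviate

$$\ell=L_n,\qquad L=\ell^\alpha,\qquad\lambda=\lambda_{n+1}=\ell^{1/\alpha}.$$

Then $\mu\ge\ell^{-1/8}$, so Lemmas 2 and 3 apply at both scales $\ell$ and $L$. For large $L_0$, $e^{\lambda_n}$ exceeds each fixed power of $L$ that appears below.

### A. Sparsity of resonances

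A site $x$ is *$0$-good* if no resonant pair has an endpoint in $B_{L_0^{d+4}}(x)$. It is *$(n+1)$-good* if both of the following hold:

1. $B_{L^{d+4}}(x)$ is $\lambda$-short.
2. At most $\ell^{7d^2}$ sites of $B_{L^{d+3}}(x)$ fail to be $n$-good.

We claim that

$$\operatorname{Prob}_V(x\text{ is not }n\text{-good})\le e^{-\lambda_n}.\tag{13}$$

For $n=0$ this holds when $\varepsilon$ is small. At level $n+1$, condition 1 fails with probability at most $L^Ce^{-2\lambda}$, by Lemma 1.

When condition 1 holds, we may test condition 2 after discarding all resonant pairs longer than $\lambda$. Discarding pairs can only make sites good. After it, the $n$-goodness of $y$ depends only on the potential in $B_{3\ell^{d+4}}(y)$. If condition 2 fails, there are $\ell$ bad sites for which these balls are disjoint. By independence, this has probability at most $(L^Ce^{-\lambda_n})^\ell\le e^{-\ell}$. This proves Eq. (13).

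### B. Regular space-time points

For $\sigma\in[L_n,2T-L_n]$, we call $(x,\sigma)$ *$n$-regular* if every $f\in\mathcal H_X$ satisfies

$$\|\Pi_xf\|\le e^{-\lambda_n}\max_{y\in B_{L_n^2}(x),\ |j|\le L_n}\|\Pi_yU'(\sigma+j,\sigma)f\|+e^{-L_n}\|f\| .\tag{14}$$

Here $j$ is an integer and $U'$ belongs to the patch of scale $L_n$ at $x$. Otherwise the point is *$n$-singular*.

Regularity depends only on the record increments in $B_{L_n^3}(x)$ during a physical time window of length at most $2L_n$. It depends on $X$ only through $X\cap B_{L_n^3}(x)$.

**Proposition.** *If $x$ is $n$-good, then for every $X$, $T$, $\sigma$ and initial Slater determinant,*

$$\mathbb P^X\big((x,\sigma)\text{ is }n\text{-singular}\big)\le e^{-\lambda_n}.\tag{15}$$

The state at the start of the window is again a Slater determinant. Hence Eq. (15) also holds conditionally on the earlier record. We prove it by induction on $n$.

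### C. Initial scale

If $x\notin X$, Eq. (14) is trivial, so let $x\in X$ be $0$-good. For $y\in B_{L_0^3}(x)$, the identities $\sum_za(z,y)^2=1$ and $\operatorname{rank}\Pi_y=\sum_ka(y,k)^2$ show that $\Pi_y$ has rank one. Write $\Pi_x=|u\rangle\langle u|$, with $\|u-|x\rangle\|\le C\varepsilon$.

We decouple this mode by replacing $e_x$ with $u$, and every other $e_k$ with $(1-\Pi_x)e_k$. We do the same in the patch, and call the resulting patch propagator $\tilde U$. The changes of the vectors have total norm at most $C\varepsilon$. By Eq. (C1), the law of the record in the window changes by at most $C(L_0)\sqrt\varepsilon$. By Eq. (B2), $\mathbb E\|U'-\tilde U\|\le C(L_0)\varepsilon$ for the propagators in Eq. (14).

In the decoupled model the occupation of $u$ is conserved. The law of $Y_x(t)-t$ is therefore a mixture of Brownian motions with drifts $+1$ and $-1$. Also $\Pi_x\tilde U(\sigma\pm L_0,\sigma)=m_\pm\Pi_x$ for scalars $m_\pm$. The number $\pm\ln|m_\pm|$ is a sum of at most two increments of $Y_x(t)-t$, of total duration $L_0$.

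For drift $\pm1$, $\ln|m_\pm|$ is thus Gaussian with mean $L_0$ and variance at most $2L_0$. It follows that $\max_\pm|m_\pm|\ge e^{\lambda_0}$, except with probability $e^{-L_0/5}$.

On this event Eq. (14) holds, provided $\|(U'-\tilde U)(\sigma\pm L_0,\sigma)\|\le e^{-L_0}$. The probability of a singular point is at most $e^{-L_0/5}+C(L_0)\sqrt\varepsilon$, which is below $e^{-\lambda_0}$ for small $\varepsilon$.

### D. Induction step

Assume the Proposition at level $n$, and let $x$ be $(n+1)$-good. Shift the start of the time window to zero. Lemma 3 with $m=1$ lets us assume $X\subset B_{L^{d+3}}(x)$, at a cost of $2e^{-L}$ in probability. Then $|X|$ and $\dim\mathcal H_X$ are at most $L^C$, and Lemma 2(b) applies.

Call an event *likely* if it fails with probability at most $L^Ce^{-2\lambda}$. An intersection of $L^C$ likely events is likely. By Eq. (9), each bound $\|G(\sigma_1,\sigma_2)\|\le e^{2\lambda}$ is likely. It suffices to show that $(n+1)$-regularity of $(x,\sigma)$ is likely.

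**Step 1. The bad points lie in few columns.** Fix any final time $T'$ and a real number $\sigma_0$. Consider the grid of points $\sigma_0+j$, $|j|\le2L$, that lie in $[\ell,2T'-\ell]$. A *fault* is an $n$-singular point $(y,\sigma')$ with $y\in X$ an $n$-good site and $\sigma'$ on the grid. Put $m=\lceil\lambda\rceil$.

If one grid point carries more than $m(5\ell^{d+3})^d$ faults, then $m$ of them have disjoint balls of radius $\ell^{d+3}$. By Lemma 3 and the induction hypothesis, this has probability at most

$$|X|^m\big[(2e^{-\lambda_n})^m+me^{-\ell}\big]\le2e^{-2\lambda}.$$

If more than $10\ell m$ grid points carry a fault, then $m$ of them have disjoint physical time windows. Successive conditioning bounds this probability by $(5L|X|e^{-\lambda_n})^m\le e^{-2\lambda}$.

Let $F$ consist of the sites of $X$ that carry a fault or are not $n$-good, and let $F^+$ be its $\ell^3$-neighborhood. The two estimates and condition 2 show that it is likely that

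$$|F|\le2\ell^{7d^2},\qquad|F^+|\le\ell^{11d^2}.\tag{16}$$

**Step 2. Decay away from the columns.** Keep this grid, and fix a source $(z,\sigma_s)$ with $z\in X$ and any contour time $\sigma_s$. We show that it is likely that

$$q(y,\sigma_1):=\|\Pi_yG(\sigma_1,\sigma_s)\Pi_z\|\le e^{-\ell/2}\tag{17}$$

for all $(y,\sigma_1)$ that satisfy three conditions:

- $y\notin F^+$.
- $\sigma_1\in[\ell^2,2T'-\ell^2]$ is a grid point within $L$ of $\sigma_0$.
- $|y-z|\ge2\ell^3$ or $|\sigma_1-\sigma_s|>\ell^2$.

By Eqs. (12) and (14), it is likely that for every $y\notin F$, every grid point $\sigma'$ and every $f$,

$$\|\Pi_yf\|\le\tfrac12\max\|\Pi_{y'}U(\sigma'',\sigma')f\|+2e^{-\ell}\|f\| .$$

The maximum runs over $|y'-y|\le\ell^2$ and $\sigma''=\sigma'+j$ with $|j|\le\ell$. We apply this to $f=G(\sigma',\sigma_s)\Pi_zv$, using

$$U(\sigma'',\sigma')G(\sigma',\sigma_s)=G(\sigma'',\sigma_s)+(1_{\sigma'\ge\sigma_s}-1_{\sigma''\ge\sigma_s})U(\sigma'',\sigma_s).$$

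The last term vanishes unless the step crosses $\sigma_s$. If it does, and $|y'-z|\ge\ell^3$, then Eq. (11) makes $\|\Pi_{y'}U(\sigma'',\sigma_s)\Pi_z\|\le e^{-\ell}$ likely. In both cases

$$q(y,\sigma')\le\tfrac12\max q(y',\sigma'')+3e^{2\lambda-\ell}.$$

The three conditions allow us to iterate this inequality $\ell$ times. The result is $q(y,\sigma_1)\le(2^{-\ell}+6e^{-\ell})e^{2\lambda}$, which proves Eq. (17).

**Step 3. Decay along the columns.** For any $s$ and $t=s+L/8$, we show that it is likely that

$$\|\Phi^\pm(t,s)\|\le e^{-\ell/4}.\tag{18}$$

Take a unit vector $v\in\operatorname{Ran}\Pi_z$ and put $\phi_u=\Phi^\pm(u,s)v$. For each $u\in(s+\ell^2,t]$, apply Steps 1 and 2 with $T'=\sigma_0=\sigma_1=u$, and with $\sigma_s=s$ or $2u-s$. It is likely that

$$\|\Pi_y\phi_u\|\le e^{-\ell/2}\quad\text{for all but }\ell^{11d^2}\text{ sites }y.\tag{19}$$

By Fubini's theorem and Markov's inequality, it is likely that Eq. (19) holds on a set of times of measure at least $L/20$.

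Suppose that this happens and that $\|\phi_u\|>e^{-\ell/3}$ throughout $[s,t]$. At each time satisfying Eq. (19), some site $y$ has $\|\Pi_y\hat\phi_u\|^2\ge\frac12\ell^{-11d^2}$. By Eq. (5), $\|\Pi_y\hat\phi_u\|\le C\lambda^d\max_k|\langle k|\hat\phi_u\rangle|$. Hence

$$\sum_k|\langle k|\hat\phi_u\rangle|^4\ge\ell^{-23d^2}.$$

The integral in Eq. (10) is then at least $\ell^{7d^2}/20\ge4\ell$. This forces $\mathcal E_t\ge e^\ell$, an event of probability at most $e^{-\ell}$.

It is therefore likely that $\|\phi_u\|\le e^{-\ell/3}$ at some time in $[s,t]$. Optional stopping for the supermartingale $\|\phi_u\|$ then makes $\|\phi_t\|\le e^{2\lambda-\ell/3}$ likely. Summing over a basis of $\mathcal H_X$ proves Eq. (18).

We now return to the original final time $T$. Since $N^+$ maps occupied orbitals onto occupied orbitals, Eq. (8) gives, for $s<t\le T$,

$$G(\sigma_1,\sigma_2)=\begin{cases}G(\sigma_1,t)\,\Phi^+(t,s)\,G(s,\sigma_2),&\sigma_2<s<t<\sigma_1,\\-G(\sigma_1,s)\,\Phi^-(t,s)^\dagger\,G(t,\sigma_2),&\sigma_1<s<t<\sigma_2.\end{cases}$$

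If $|\sigma_1-\sigma_2|\ge L/3$, an interval of length $L/8$ on a single branch lies strictly between the two points. By the symmetry in Eq. (8), we may take it on the forward branch. For each such pair it is thus likely that

$$\|G(\sigma_1,\sigma_2)\|\le e^{4\lambda-\ell/4}\le e^{-\ell/5}.\tag{20}$$

**Step 4. Regularity at the next scale.** We may assume $x\in X$. Let $\tau=\lfloor L/2\rfloor$. Apply Steps 1 and 2 with $T'=T$, $\sigma_0=\sigma_s=\sigma^*$ and $z=x$. By Eq. (16), there is a radius $\rho\in[L,2L]$ for which the shell

$$\Sigma=\{y:\big||y-x|-\rho\big|\le\ell^2\}$$

avoids $F^+$. The adjoint of Eq. (17) reads

$$\|\Pi_xG(\sigma,\sigma+j)\Pi_y\|\le e^{-\ell/2}\qquad(y\in\Sigma,\ |j|\le\tau).\tag{21}$$

Put $\chi=\Pi_{B_\rho(x)}$, $U_j=U(\sigma+j,\sigma+j-1)$ and $f_j=U(\sigma+j,\sigma)f$. Because $G(\sigma,\sigma+j)U_j=G(\sigma,\sigma+j-1)-\delta_{j,1}$, a telescoping sum gives

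$$\chi f=G(\sigma,\sigma-\tau)\chi f_{-\tau}-G(\sigma,\sigma+\tau)\chi f_\tau+\sum_{j=1-\tau}^{\tau}G(\sigma,\sigma+j)[\chi,U_j]f_{j-1}.\tag{22}$$

By Eq. (11), it is likely that $\|\Pi_yU_j\Pi_z\|\le e^{2\lambda-\mu|y-z|/3}$ and $\|U(\sigma+j,\sigma)\|\le e^{CL}$ for all $y,z\in X$ and $|j|\le\tau$.

Apply $\Pi_x$ to Eq. (22). The first two terms are controlled by Eq. (20). In the sum, the block $\Pi_y[\chi,U_j]\Pi_z$ vanishes unless exactly one of $y,z$ lies in $B_\rho(x)$. There are three cases.

- If $z\in B_{L^2}(x)$ and $y\in\Sigma$, Eq. (21) bounds the coefficient of $\|\Pi_zf_{j-1}\|$ by $e^{2\lambda-\ell/2}$.
- If $z\in B_{L^2}(x)$ and $y\notin\Sigma$, then $|y-z|\ge\ell^2$. The coefficient is at most $e^{4\lambda-\mu\ell^2/3}\le e^{-\ell}$.
- If $z\notin B_{L^2}(x)$, then $|y-z|\ge L^2/2$. These terms sum to at most $e^{CL-\mu L^2/6}\|f\|\le e^{-2L}\|f\|$.

Altogether it is likely that, for every $f$,

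$$\|\Pi_xf\|\le L^Ce^{-\ell/5}\max_{z\in B_{L^2}(x),\ |j|\le L}\|\Pi_zU(\sigma+j,\sigma)f\|+e^{-2L}\|f\| .$$

By Eq. (12), it is likely that replacing $U$ by the patch propagator of scale $L$ costs at most another $e^{-2L}\|f\|$. Since $L^Ce^{-\ell/5}\le e^{-\lambda}$, we obtain Eq. (14) at level $n+1$. The total failure probability is at most $L^Ce^{-2\lambda}+2e^{-L}\le e^{-\lambda}$, which completes the induction. $\square$

## IV. Entanglement Entropy: Absence of MIPT

### A. Decay of correlations

Take $X=\Lambda$. In this section $L=L_n\le T$ and $\lambda=\lambda_n$. Let $x$ be $n$-good, put $B=B_{L^3}(x)$, and suppose that $(x,T)$ is $n$-regular. We apply Eq. (14) to $f=P_Tg$, where $g$ is any unit vector with $\Pi_Bg=0$.

For $j\ge0$ we have $U'(T\pm j,T)=N'^\pm(T,T-j)^\dagger$. Since $U'$ commutes with $\Pi_B$, $\Pi_yU'g=0$ for $y\in B$. For the upper sign we may therefore replace $P_Tg$ by $-(1-P_T)g$. For both signs,

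$$\|\Pi_yU'(T\pm j,T)P_Tg\|\le\|\Phi^\pm(T,T-j)\Pi_y\|+\|(N^\pm-N'^\pm)(T,T-j)\Pi_y\| .$$

The right side does not depend on $g$. Its mean is at most $C\lambda^d$, by $\mathbb E\|\phi_t\|^2\le1$, Eq. (5) and Lemma 2(a). We sum over $y$ and $j$, and use the trivial bound one on the exceptional events of Eqs. (13) and (15). This gives

$$\overline{\|(1-\Pi_{B_{L^3}(x)})P_T\Pi_x\|}\le L^Ce^{-\lambda}\tag{23}$$

for every $x$, uniformly in $\Lambda$.

To return to the site basis, let $Q$ project on the complement of the sites in $B_{3L^3}(k)$. Then

$$\|QP_T|k\rangle\|\le\sum_{x\notin B_L(k)}a(x,k)+\sum_{x\in B_L(k)}\Big[\|(1-\Pi_{B_{L^3}(x)})P_T\Pi_x\|+\|Q\Pi_{B_{2L^3}(k)}\|\Big].$$

The last norm is at most the sum of $a(y,k')$ over $y\in B_{2L^3}(k)$ and $k'\notin B_{3L^3}(k)$. Lemma 1 gives $\overline{a(y,k')}\le2\varepsilon^{|y-k'|}$. Hence

$$\overline{\|QP_T|k\rangle\|}\le L^Ce^{-\lambda}.\tag{24}$$

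Choose the largest $n$ with $3L_n^3\le\min(r,T)$. Then $\lambda_n\ge[\min(r,T)/3]^{1/(3\alpha^3)}$, and Eq. (2) follows with $\zeta=1/(4\alpha^3)$. If no such $n$ exists, Eq. (2) holds after enlarging $C$.

### B. Area law and purification

Let $1_A$ project on the sites of $A$, and let $\nu_i$ be the eigenvalues of $1_AP_T1_A$. The entropy $S_A$ is the sum of their binary entropies, each of which is at most $2\sqrt{\nu_i(1-\nu_i)}$. These square roots are the singular values of $(1-1_A)P_T1_A$. The trace norm is at most the sum of the column norms, so

$$S_A\le2\sum_{k\in A}\|(1-1_A)P_T|k\rangle\| .\tag{25}$$

At most $(2r+1)^d|\partial A|$ sites of $A$ lie at distance $r$ from $\Lambda\setminus A$. Summing Eq. (2) over $k\in A$ proves Eq. (3).

A mixed, number-conserving Gaussian state is a mixture of Slater determinants, so the Proposition and Lemma 2(a) hold for its record. It is also the restriction of a Slater determinant on the system together with idle reference modes. The derivation of Eq. (24) applies to that purification, with the reference modes included in $Q$. Equation (25) with $A=\Lambda$ then gives Eq. (4). This completes the proof of the Theorem. $\square$

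The theorem also controls the observable used to locate the transition in Ref. [8], the covariance $G_{AB}=\sum_{x\in A,y\in B}|\langle c_x^\dagger c_y\rangle|^2$. For regions at distance greater than $r$, Eq. (2) gives

$$\limsup_{T\to\infty}\overline{G_{AB}}\le C|A|e^{-r^\zeta}.$$

For strips separated by a fixed fraction of the system size, this tends to zero at every $\gamma>0$. Both the growth expected in the area$\times$log phase and the constant value expected at a critical point are excluded.

## V. Conclusion and Outlook

We have shown that sufficiently strong disorder removes the entanglement transition of continuously monitored free fermions in every dimension. The threshold $w_0J$ and the bound on the area-law coefficient are independent of $\gamma$. The result therefore holds for arbitrarily weak monitoring, with the long-time limit taken first. In particular, the NL$\sigma$M stiffness of Ref. [8] cannot be extrapolated to strong disorder and $\gamma_{\mathsf m}\to0$.

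We have not proved that the area$\times$log phase exists at weak disorder. If the NL$\sigma$M prediction is accepted there, the theorem implies that this phase ends at a finite, nonzero disorder strength. In $d=2$ that endpoint cannot be an Anderson transition of the unmonitored system, which scaling theory finds to be localized at any disorder [19].

The constant $w_0$ given by the proof is very large and the exponent $\zeta$ is very small. We expect the true spatial decay to be exponential. The proof also uses invertible propagators and Gaussian states, so projective measurements and interactions require further work.

## Appendix A: Resonant pairs

We use the two-box event of Ref. [16]. That fixed-energy estimates control such events is known [20], and we include a short argument.

Let $r=|x-k|$ and $\rho=\lfloor(r-1)/2\rfloor$, so that the boxes $Q_x=B_\rho(x)$ and $Q_k=B_\rho(k)$ are disjoint. Put $D=2d\,3^d$ and $\eta=\varepsilon^2/D$. Each box has at most $D^{\rho+1}$ boundary bonds $(w,w')$, with $w$ inside and $w'$ outside.

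Let $g_k(E)$ be the resolvent of $h$ restricted to $Q_k$. Define $\mathcal S_k$ as the set of eigenvalues of that restriction, together with all real $E$ for which

$$|J\langle k|g_k(E)|w\rangle|\ge\eta^{\rho+1}\quad\text{for some }w\text{ with }|w-k|=\rho .$$

Define $\mathcal S_x$ in the same way. The pair is *resonant* if $\mathcal S_x\cap\mathcal S_k\ne\emptyset$.

If $hu=Eu$ and $E\notin\mathcal S_k$, the eigenvalue equation on $Q_k$ gives

$$|u(k)|\le\eta^{\rho+1}\sum_{(w,w')}|u(w')| .\tag{A1}$$

The right side is smaller than $\max|u|$. Applying this at $x$ shows that every eigenvector assigned to $x$ has its energy in $\mathcal S_x$. For a nonresonant pair, all these eigenvectors thus obey Eq. (A1) at $k$. Minkowski's inequality and completeness of the eigenbasis give $a(x,k)\le(D\eta)^{\rho+1}\le\varepsilon^r$. The same holds with $x$ and $k$ exchanged.

For the probability we use the strong-disorder fractional-moment bound [21,22]. Expand the resolvent in self-avoiding walks and use $\sup_a\overline{|V-a|^{-1/2}}\le2W^{-1/2}$. For real $E$, $|w-k|=\rho$ and $4d\sqrt{J/W}\le\frac12$, this gives

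$$\overline{|J\langle k|g_k(E)|w\rangle|^{1/2}}\le\sum_{m\ge\rho}(2d)^m\big(2\sqrt{J/W}\big)^{m+1}\le\big(4d\sqrt{J/W}\big)^{\rho+1}.$$

A fixed energy therefore belongs to $\mathcal S_k$ with probability at most $(C\sqrt{J/(\eta W)})^{\rho+1}$.

The set $\mathcal S_k$ is compact. It has at most $3|Q_k|^2$ boundary points, since each matrix element of $g_k$ is a rational function of degree at most $|Q_k|$ that vanishes at infinity. If $\mathcal S_x$ and $\mathcal S_k$ meet, the minimum of their intersection is a boundary point of one of them. The two sets are independent. Conditioning on each in turn bounds the probability of resonance by

$$6(2\rho+1)^{2d}\big(C\sqrt{J/(\eta W)}\big)^{\rho+1},$$

which is at most $\varepsilon^r$ for large $W/J$. $\square$

## Appendix B: Locality of the propagators

### 1. Weighted estimate

We use a Combes–Thomas weight [23] that commutes with $h$. Let $B_r(z)$ be $\lambda$-short, and set

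$$\theta(y)=\mu\min(|y-z|,r),\qquad\omega=\sum_ye^{\theta(y)}\Pi_y,\qquad Z=\omega\sum_ke^{-\theta(k)}|k\rangle\langle k| .$$

Then $Z-1=\sum_{y,k}(e^{\theta(y)-\theta(k)}-1)\Pi_y|k\rangle\langle k|$. Only terms with $y$ or $k$ in $B_r(z)$ contribute. Equation (5) and the Schur test give $\|Z-1\|\le C\mu\lambda^{d+1}\le\frac12$.

In model $X$ we have $\omega p_k\omega^{-1}=\Pi_XZ|k\rangle\langle k|Z^{-1}\Pi_X$. The nonzero $p'_k$ of a patch have the same form. Consequently

$$\sum_k\|\omega p_k\omega^{-1}v\|^2\le C\|v\|^2,\qquad\Big\|\sum_k\beta_k^\pm\,\omega p_k\omega^{-1}\Big\|\le C .$$

Let $N$ be any of $N^\pm,N'^\pm$ over an interval of length $t$. The Hamiltonian drops out of the Itô differential of $\|\omega Nv\|^2$. Equation (7) and Gronwall's inequality give $\mathbb E\|\omega Nv\|^2\le e^{Ct}\|\omega v\|^2$. Summing over a basis of $\operatorname{Ran}\Pi_z$,

$$\mathbb E\|(1-\Pi_{B_r(z)})N\Pi_z\|^2\le C\lambda^de^{Ct-2\mu r}.\tag{B1}$$

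Without the weight, the same argument gives $\mathbb E\|Nv\|^2\le e^{Ct}\|v\|^2$ for any family with $\sum_kp_k\le1$. This includes the decoupled families of Sec. III C.

### 2. Comparison of two propagators

Let two families with $\sum_kp_k\le1$ and $\sum_kp'_k\le1$ be driven by the same record. Subtracting their equations (7) and applying the same argument gives

$$\mathbb E\|(N_t-N_t')v\|^2\le Ce^{Ct}\int_0^t\mathbb E\Big(\sum_k\sum_{m=1,2}\|(p_k^m-p_k'^m)N'_uv\|\Big)^2du .\tag{B2}$$

We apply this to model $X$ and its patch of radius $r=L^3$. For $y\in B_r(x)$, Eq. (5) gives $\sum_k\|(p_k^m-p_k'^m)\Pi_y\|\le C\lambda^d$.

For $y\in B_{r/2}(x)$, this sum is at most $e^{-r/5}$. Indeed, a term with $k\in B_{3r/4}(x)$ is at most $4\|e_k-e_k'\|\le4\sum_{y'\notin B_r(x)}a(y',k)$, and every other term is at most $2a(y,k)$.

Now let $v\in\operatorname{Ran}\Pi_z$ with $z\in B_{r/4}(x)$. The vector $N'_uv$ stays in the range of $\Pi_{B_r(x)}$, and Eq. (B1) controls its part outside $B_{r/2}(x)$. Therefore

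$$\mathbb E\|(N-N')\Pi_z\|^2\le L^Ce^{Ct-\mu L^3/2}.\tag{B3}$$

Since $\mu\ge L^{-1/8}$, this proves Lemma 2(a).

### 3. Contour propagators

Every $U(\sigma,\sigma')$ has the form $N_1^\dagger N_2$, where each $N_i$ is $1$, $N^+$ or $N^-$, and the total duration is $|\sigma-\sigma'|$. Thus

$$\Pi_zU\Pi_{z'}=(N_1\Pi_z)^\dagger N_2\Pi_{z'} .$$

For $z\ne z'$, the balls of radius $|z-z'|/3$ around the two sites are disjoint. Equation (B1) and the Cauchy–Schwarz inequality give Eq. (11), for both $U$ and $U'$. For $z=z'$ the unweighted bound suffices.

To prove Eq. (12), sum the blocks $\Pi_y(U-U')\Pi_z$ over the at most $(3e^L)^d$ sites $z\in X$. For $z\in B_{L^3/4}(x)$, use Eq. (B3) for each factor. For the other $z$, use Eq. (11) for $U$ and $U'$ separately. Each block has mean norm at most $e^{CL-\mu L^3/15}$, and Eq. (12) follows. $\square$

## Appendix C: Locality of the measurement record

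### 1. Continuity of the Born measure

Let $K$ and $\tilde K$ correspond to vectors $e_k$ and $\tilde e_k$, with the same Hamiltonian and record. Itô's formula gives

$$\frac d{dt}\mathbb E_0\langle K\psi,\tilde K\psi\rangle=\sum_k\mathbb E_0\big\langle K\psi,(n_k\tilde n_k-\tfrac12n_k^2-\tfrac12\tilde n_k^2)\tilde K\psi\big\rangle .$$

The operator in parentheses has norm at most $\|n_k-\tilde n_k\|\le2\|e_k-\tilde e_k\|$. For any event $E$ determined by time $t$, it follows that

$$|\mathbb P(E)-\tilde{\mathbb P}(E)|\le\big(\mathbb E_0\|K\psi-\tilde K\psi\|^2\big)^{1/2}\le\Big(4t\sum_k\|e_k-\tilde e_k\|\Big)^{1/2}.\tag{C1}$$

### 2. Decoupling of distant regions

The argument is a version of the Lieb–Robinson bound for Markovian dynamics [24]. Put $R=L^{d+3}$, $r=5L$ and $I_i=B_{R/2}(x_i)$. Call the measurement channel $k$ *near* if $k$ lies in some $I_i$, and *far* otherwise.

First we truncate the channels. For a near channel, set $\tilde e_k=\Pi_{X\cap B_r(k)}|k\rangle$. For a far channel, remove from $e_k$ the modes in $\bigcup_iB_{R/2-r}(x_i)$. By Eq. (5), $\sum_k\|e_k-\tilde e_k\|\le me^{-3L}$. By Eq. (C1), probabilities change by at most $\frac12me^{-L}$.

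Next we average over the records outside $\bigcup_iB_{L^3}(x_i)$, on which the events do not depend. Each such channel with $\tilde e_k\ne0$ contributes the dissipator

$$\tilde n_k\varrho\,\tilde n_k-\tfrac12\{\tilde n_k^2,\varrho\}=\tfrac14\|\tilde e_k\|^4(Z_k\varrho Z_k-\varrho),\qquad Z_k=1-2\tilde n_k/\|\tilde e_k\|^2 .$$

It is therefore equivalent to applying the even unitary $Z_k$ at independent Poisson times, with rate at most $\frac14$.

Fix these times. Start at time $2L$ from the modes in $B_{L^3+r}(x_i)$, and build a backward light cone by adding the support of every gate that meets it. The Hamiltonian does not enlarge the cone, because it commutes with every $\Pi_y$. Gates outside the cones do not affect the law of the retained records.

A cone can meet a far gate only after leaving $B_{R/2-r}(x_i)$. This requires a time-ordered chain of $\nu=\lfloor L^{d+2}/25\rfloor$ near gates, with consecutive centers within distance $2r$. The expected number of such chains is at most

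$$m\,L^C\,\frac{(CL^{d+1})^\nu}{\nu!}\le\tfrac12me^{-L}.$$

We may thus delete all far channels, with a total error of at most $me^{-L}$.

The remaining channels form $m$ groups that act on the disjoint sets of modes $X\cap D_i$, so their Kraus operators commute. Condition on all the diffusive records of the first $i-1$ groups. The state is still a Slater determinant, and its restriction to the modes $X\cap D_i$ is a mixture of Slater determinants. The probability of $\bigcap_iE_i$ is therefore at most the product of the largest probabilities of $E_i$ in the isolated groups.

Finally, apply the same truncation with $m=1$ to model $X\cap D_i$. It produces the same isolated group, with error at most $e^{-L}$. This proves Lemma 3. $\square$
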